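\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{notation}[proposition]{Notation}

\newcommand{\p}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\k}{\mathbf{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Pen}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
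\DeclareMathOperator{\dist}{dist}

\title[Wild degenerations of Cremona transformations]{Wild degenerations and the Lie algebra of the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Noether--Castelnuovo theorem fails in one-parameter families, even after base change and even if generators of any bounded degree are allowed. We prove a generation theorem that replaces it, determine which curves can split off in a degeneration, and compute the Lie algebra of the plane Cremona group, which Mumford asked for.
\end{abstract}
\maketitle

\section{Introduction}
We work over an algebraically closed field $\k$, whose characteristic is arbitrary except in Theorem~\ref{Thm:Lie}. By the Noether--Castelnuovo theorem, the Cremona group $\Bir(\p^2)$ is generated by $\PGL(3,\k)$ and the standard quadratic involution $\sigma$.

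Algebraic families of birational maps, also called morphisms to $\Bir(\p^2)$, were introduced in \cite{De}. The degree can drop in such a family, because the homaloidal net acquires a fixed curve, and this prevents $\Bir(\p^2)$ from being an ind-group \cite{BF13}. In the simplest example, the three base-points of a quadratic map become collinear. Blanc and Calabri \cite{BC} found the degrees $d$ for which every map of smaller degree is a limit of maps of degree $d$, and they obtained all the degenerations they needed by composing this example with other quadratic families. Are there any other degenerations? In other words, does the Noether--Castelnuovo theorem hold in families?

One has to allow base changes here, since monodromy can permute the base-points. We therefore let $K$ be an algebraic closure of $\k((t))$ and $R$ its valuation ring. A \emph{family} is a birational map of $\p^2_K$ given by three forms with coefficients in $R$ whose reductions define a birational map of $\p^2_\k$. Families form a group $\G$. Those in the subgroup generated by $\PGL(3,R)$ and $\sigma$ are \emph{tame}, and the others are \emph{wild}. Since $K$ is algebraically closed, each family is a product of linear and quadratic maps over $K$. The question is whether the factors can be chosen to have limits.

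The answer is no, and allowing more complicated factors does not help. Recall that the \emph{length} of a birational map is the least number of de Jonqui\`eres maps of which it is a product \cite{BF19}. It is at most the degree. The degree and length of a family are those of the map of $\p^2_K$.

\begin{theorem}\label{Thm:Wild}
For each $N\ge 1$ there is a morphism $\varphi\colon\A^1\to\Bir(\p^2)$ with $\varphi(0)=\id$ whose germ at $0$ is not, after any base change, a product of families of length at most $N$.

In particular, wild families exist, and $\G$ is not generated by families of bounded degree.
\end{theorem}

So no finite list of elementary degenerations produces all degenerations by composition. The examples are explicit:
\begin{equation}\label{Eq:Example}
\begin{gathered}
\varphi(t)=\delta_t^{-1}\circ\psi^{-1}\circ\theta_{t^2}\circ\psi\circ\delta_t,\\
\theta_t(x,y)=(x+t/y,\,y),\qquad \delta_t(x,y)=(x,ty),
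\end{gathered}
\end{equation}
where $\psi$ is a map of large degree with nine base-points, such as the Halphen maps of \cite[\S6]{BC}. Thus $\varphi$ is a tame family written in rescaled coordinates. Rescaling is in fact the only operation that has to be added.

\begin{theorem}\label{Thm:Generation}
Let $H\subset\G$ be a subgroup containing $\PGL(3,R)$ and $\sigma$. Suppose that $\alpha\varphi\beta\in H$ whenever $\varphi\in H$, the maps $\alpha,\beta\in\PGL(3,K)$ are diagonal, and $\alpha\varphi\beta\in\G$. Then $H=\G$.
\end{theorem}

Write a family as $[f_0:f_1:f_2]$, where the $f_i$ have coefficients in $R$ and no common factor. Its \emph{fixed curves} are the irreducible curves on which the three reductions vanish. An irreducible plane curve is \emph{contractible} if some Cremona transformation contracts it to a point. This is much stronger than being rational: in characteristic $0$, a general rational sextic is not contractible (see \cite{KM}).

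\begin{theorem}\label{Thm:Fixed}
An irreducible plane curve is a fixed curve of some family if and only if it is contractible.
\end{theorem}

Mumford \cite{Mum} asked for a topology on $\Bir(\p^2)$, and for a Lie algebra made, roughly, of the meromorphic vector fields that integrate into analytic families of Cremona transformations. The topology was constructed in \cite{BF13}. The vector fields that generate one-parameter \emph{groups} were classified in \cite{MN}, but they are closed neither under sums nor under brackets. With arbitrary families one does get a Lie algebra, and Theorem~\ref{Thm:Fixed} allows us to compute it.

\begin{theorem}\label{Thm:Lie}
Suppose that $\k$ has characteristic $0$. For a rational vector field $\xi$ on $\p^2$, the following are equivalent:
\begin{enumerate}[$(1)$]
\item There are an integer $n\ge1$ and a morphism $\varphi$ from a neighbourhood of $0\in\A^1$ to $\Bir(\p^2)$ such that $\varphi(t)=\id+t^n\xi+O(t^{n+1})$.
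\item The field $\xi$ lies in the Lie algebra generated by the conjugates of $\partial/\partial y$ under $\Bir(\p^2)$.
\item Every irreducible curve along which $\xi$ has a pole is contractible.
\end{enumerate}
Moreover, for each $n$, every family is congruent modulo $t^n$ to a tame family.
\end{theorem}

Formal or analytic families in $(1)$ give the same vector fields. By the last assertion, wildness cannot be detected at any finite order.

The proofs use the graph of rational pencils, whose loops are known by work of Iskovskikh and Wright. We specialise pencils along a valuation, which gives a version for pencils of the semicontinuity of the length proved in \cite{BF19}. The main new point is that a path of pencils, each of degree at least $2$ on a curve of the special fibre, preserves the local ring of the total space at that curve (Proposition~\ref{Prop:Germ}). Theorems~\ref{Thm:Generation} and~\ref{Thm:Fixed} follow from this. For Theorem~\ref{Thm:Wild} we use these local rings to build a cocycle on the graph. Checking an invariant on elementary relations is also the method of \cite{LZ} over non-closed fields, but the obstruction found there is Galois-theoretic and disappears after base change. As an application, we show that the word metric of $\Bir(\p^2_{\mathbb C})$ depends on the compact generating set (Corollary~\ref{Coro:Word}).

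We end with a comparison with $\Aut(\A^2)$. Nagata \cite{Nag} showed that Jung's theorem fails over a discrete valuation ring. His automorphism is a rescaled tame one, and it is the model for \eqref{Eq:Example}. The approximation statement of Theorem~\ref{Thm:Lie} is an analogue of Anick's theorem \cite{Ani}. For $\Aut(\A^2)$, wildness can be read off from the essentially unique factorisation in an amalgamated product. This argument is not available for $\Bir(\p^2_K)$, which is not a non-trivial amalgam \cite[Appendix]{CL}.

\section{Families, valuations and pencils}
\subsection{Families and Gauss valuations}
We denote by $\m$ the maximal ideal of $R$ and by $F$ the function field of $\p^2_K$. A \emph{chart} is a pair $(x,y)$ with $F=K(x,y)$. Its \emph{Gauss valuation} assigns to a polynomial in $x,y$ the least valuation of its coefficients. It is the only extension to $F$ of the valuation of $K$ for which $x,y$ are units with algebraically independent residues. The residue field of a Gauss valuation $w$ is written $\k(w)$. It is a field of rational functions in two variables.

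Consequently, $\G$ is the stabiliser in $\Bir(\p^2_K)$ of the Gauss valuation of the standard affine coordinates. We often view its elements as automorphisms of $F$. A morphism from a smooth pointed curve to $\Bir(\p^2)$ gives an element of $\G$, once the completed local ring of the curve is embedded in $R$. Every finite extension of $\k((t))$ embeds in $K$, so a factorisation after base change gives a factorisation in $\G$.

The constant families are tame, by the Noether--Castelnuovo theorem.

\begin{lemma}\label{Lem:Jonq}
Let $\OO=R[x]_{\m R[x]}$. For $\gamma\in\PGL(2,R)$ and $A\in\PGL(2,\OO)$, the family $(x,y)\mapsto(\gamma(x),A(y))$ is tame.
\end{lemma}
\begin{proof}
In the local rings $R$ and $\OO$, each element is a sum of two units. Over these rings, $\PGL(2)$ is thus generated by $\PGL(2,\k)$ and the multiplications by units. Each unit of $\OO$ is a product of factors $(ax+b)^{\pm1}$, with $a,b\in R$ not both in $\m$. It remains to consider $(x,(ax+b)y)$. If $a$ is a unit, this map is conjugate to $(x,xy)$ under $\PGL(3,R)$. If $b$ is a unit, we write $ax+b=x(a+b/x)$ and conjugate by $(1/x,y)$ to return to the first case.
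\end{proof}

Since $\PGL(3,R)$ is transitive on $\p^2(K)$, it follows that all families of length at most $1$, and in particular all quadratic families, are tame.

\subsection{The graph of pencils}
\begin{definition}
Let $E$ be a field of rational functions in two variables over an algebraically closed field $L$. The graph $\Pen(E)$ has as vertices the subfields $L(x)$, and as edges the pairs $\{L(x),L(y)\}$, where $E=L(x,y)$. Its vertices are called \emph{pencils}. A \emph{triangle} is a triple $L(x_1),L(x_2),L(x_3)$ with $E=L(x_1,x_2)$ and $x_1x_2x_3=1$.
\end{definition}

An edge is the same as a birational model $\p^1\times\p^1$ with its two rulings. A triangle consists of the pencils of lines through three non-collinear points of a birational model $\p^2$. Two distinct pencils of lines of a plane are adjacent, so a map of length at most $N$ moves a pencil of lines by a distance at most $N+1$.

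\begin{proposition}[Iskovskikh, Wright]\label{Prop:Wright}
The graph $\Pen(E)$ is connected, and becomes simply connected when its triangles are filled in.
\end{proposition}
\begin{proof}
By \cite{Wri}, which builds on \cite{Isk} (see also \cite{Bla}), the Cremona group is the product of $\Aut(\p^2)$, $\Aut(\p^1\times\p^1)$ and the de Jonqui\`eres group, amalgamated along their pairwise intersections. Equivalently, the associated coset complex is connected and simply connected. This complex is obtained from $\Pen(E)$ by attaching, for each model $\p^2$, a cone over the complete graph on its pencils of lines. The loops of that complete graph are generated by triples of points, and a collinear triple is subdivided into three non-collinear ones by a fourth point.
\end{proof}

A \emph{divisor} of $E$ is an irreducible curve on a smooth model, identified with its strict transforms. Its \emph{degree over a pencil} $L(x)$ is the degree of the restriction of $x$ to it. This is $0$ if the divisor lies in a fibre.

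\begin{notation}
For a divisor $C$, we denote by $\Pen_C$ the set of pencils over which $C$ has degree at most $1$.
\end{notation}

\begin{remark}\label{Rem:Horizontal}
If $\{p,q\}$ is an edge and $p\notin\Pen_C$, then $C$ is a curve on the corresponding model $\p^1\times\p^1$ and dominates both factors. Indeed, exceptional divisors and fibres have degree at most $1$ over $p$.
\end{remark}

The next lemma is classical.

\begin{lemma}\label{Lem:Contractible}
An irreducible curve $C\subset\p^2$ is contractible if and only if some Cremona transformation sends it birationally onto a line, and if and only if $\Pen_C\ne\emptyset$.
\end{lemma}
\begin{proof}
A line has all three properties. Consider a divisor extracted by $n$ successive blow-ups above a point. A quadratic map based at this point and two general points lowers $n$ by one, and turns the divisor into a line if $n=1$. So contractible curves can be sent onto lines. Finally, suppose that $C$ has degree at most $1$ over $L(x)$, where $E=L(x,y)$. In the plane with coordinates $x,y$, the divisor $C$ is exceptional, a line, or a graph $y=f(x)$. In the last case we replace $y$ by $y-f(x)$.
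\end{proof}

\section{Specialisation of pencils and fixed curves}
In this section, $w$ is the Gauss valuation of some chart of $F$, and a bar denotes the residue in $\k(w)$.

\subsection{Specialisation}
An element $x\in F$ is \emph{$w$-normalised} if $w(x)=0$ and $\bar x\notin\k$.

\begin{lemma}\label{Lem:Normalised}
Each $x\in F\setminus K$ can be written $c+rz$, with $c\in K$, $r\in K^*$ and $z$ a $w$-normalised element. Two $w$-normalised generators of a pencil differ by an element of $\PGL(2,R)$.
\end{lemma}
\begin{proof}
Write $x=f/h$, where $f,h$ are polynomials in a chart defining $w$ and $w(h)=0$. Choose a monomial whose coefficient in $h$ is a unit, and $c\in K$ such that it does not occur in $f-ch$. Choose $r$ with $w(f-ch)=w(r)$. The residue of $(f-ch)/r$ is not proportional to $\bar h$, so $(x-c)/r$ is normalised.

For the second assertion, scale the matrix relating the two generators so that its entries are in $R$ and not all in $\m$. If its reduction had rank one, the residue of the second generator would be in $\k\cup\{\infty\}$.
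\end{proof}

\begin{definition}
Let $e=\{p,q\}$ be an edge of $\Pen(F)$, and let $x,y$ be $w$-normalised generators of $p,q$.
\begin{enumerate}[$(1)$]
\item The \emph{specialisation} $p^w$ is the algebraic closure of $\k(\bar x)$ in $\k(w)$.
\item The \emph{model} $M^w_e$ is $\p^1_R\times_R\p^1_R$, with coordinates $x,y$.
\item The edge $e$ is \emph{$w$-regular} if $\bar x,\bar y$ are algebraically independent, that is, if $w$ is the Gauss valuation of $(x,y)$.
\end{enumerate}
\end{definition}

If $e$ is not $w$-regular, the centre of $w$ on $M^w_e$ is a curve of the special fibre that dominates both factors.

In the next two proofs we descend to a noetherian base. Each involves finitely many charts, including one that defines $w$. For a large enough finite extension $K'$ of $\k((t))$, these charts generate the same field $F'$ over $K'$. The valuation ring $R'$ of $K'$ is a complete discrete valuation ring with residue field $\k$, and we denote by $s$ a uniformiser. The restriction of $w$ to $F'$ is discrete, with uniformiser $s$ and residue field $\k(w)$.

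\begin{lemma}\label{Lem:Special}
Let $e=\{p,q\}$ be an edge, with $w$-normalised generators $x,y$.
\begin{enumerate}[$(1)$]
\item If $e$ is $w$-regular, then $\{p^w,q^w\}$ is an edge of $\Pen(\k(w))$. Otherwise $p^w=q^w$, and this field is a vertex of $\Pen(\k(w))$. Hence specialisation does not increase distances.
\item If $p^w=\k(\bar x)$, then $p$ belongs to a $w$-regular edge.
\end{enumerate}
\end{lemma}
\begin{proof}
Both assertions are clear if $e$ is $w$-regular. Otherwise, let $B_0$ be the local ring of the model of $e$ over $R'$ at the centre of $w$. It is regular of dimension $2$, and $\k(w)$ is transcendental over its residue field. Blow up the successive centres of $w$. By a theorem of Zariski and Abhyankar \cite[Proposition~3]{Abh}, this gives a finite sequence
\begin{equation}\label{Eq:Blowups}
B_0\subset B_1\subset\dots\subset B_m
\end{equation}
of regular local rings of dimension $2$, such that $w$ is the valuation of the exceptional curve of the blow-up of $B_m$. This curve is $\p^1_\ell$, where the residue field $\ell$ of $B_m$ is finite over both $\k(\bar x)$ and $\k(\bar y)$. Thus $\k(w)$ is purely transcendental over $\ell$, and $p^w=\ell=q^w$. The field $\ell$ is rational by L\"uroth's theorem. This proves $(1)$.

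For $(2)$, let $\OO=R'[x]_{(s)}$. As $\bar y\in\k(\bar x)$, there is $y_0\in y+\OO$ with $w(y_0)>0$, and $B_0=\OO[y_0]_{(s,y_0)}$. Suppose that $B_i=\OO[y_i]_{(s,y_i)}$. If the residue of $y_i/s$ is transcendental over $\k(\bar x)$, then $w$ is the Gauss valuation of $(x,y_i/s)$ and we are done. Otherwise this residue lies in $\k(\bar x)$, and $B_{i+1}=\OO[y_{i+1}]_{(s,y_{i+1})}$ for some $y_{i+1}\in y_i/s+\OO$. The process stops because \eqref{Eq:Blowups} is finite.
\end{proof}

\subsection{Local rings along a path}
\begin{proposition}\label{Prop:Germ}
Let $C$ be a divisor of $\k(w)$, and let $p_1,\dots,p_n$, with $n\ge1$, be a path in $\Pen(F)$ such that no $p_i^w$ belongs to $\Pen_C$. Let $e$ be a $w$-regular edge containing $p_1$, and let $B\subset F$ be the local ring of $M_e^w$ at the generic point of $C$.
\begin{enumerate}[$(1)$]
\item The ring $B$ contains the $w$-normalised generators of all the $p_i$.
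\item If $e'$ is a $w$-regular edge containing $p_n$, then $B$ is also the local ring of $M_{e'}^w$ at the generic point of $C$.
\end{enumerate}
\end{proposition}
\begin{proof}
The statement makes sense by Remark~\ref{Rem:Horizontal}. Let $x_i$ be any $w$-normalised generator of $p_i$, descend to $K'$, and put $\OO_i=R'[x_i]_{(s)}$. This is an excellent discrete valuation ring. Call \emph{germ over $p_i$} a regular local ring $D$ of dimension $2$, with fraction field $F'$, such that:
\begin{itemize}
\item $D$ dominates $\OO_i$ and is essentially of finite type over it;
\item $sD$ is prime, and $D_{sD}$ is the valuation ring of $w$;
\item $D/sD\subset\k(w)$ is the valuation ring of $C$.
\end{itemize}

$(a)$ \emph{There is at most one germ over $p_i$.} Two germs are the local rings of normal projective $\OO_i$-models $Y_1,Y_2$ of $F'$ at closed points $b_1,b_2$. Let $Y$ be the normalisation of the graph of $Y_1\dashrightarrow Y_2$. Let $b\in Y$ be the centre of the rank two valuation composed of $w$ and $C$. It is mapped to $b_1$ and to $b_2$.

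Suppose that $Y\to Y_1$ is not an isomorphism above $b_1$. By Zariski's main theorem, the fibre of $b_1$ is connected of dimension one, so it contains a curve $Z$ through $b$. As $Y\to Y_1\times_{\OO_i} Y_2$ is finite, $Z$ is mapped onto a component of the special fibre of $Y_2$ through $b_2$. The only such component is the divisor of $w$. So $Z$ is the divisor of $w$, which is not contracted in $Y_1$, a contradiction. By symmetry, both germs are equal to $\OO_{Y,b}$.

$(b)$ \emph{Two consecutive pencils $p_i,p_{i+1}$ have a common germ.} If their edge is $w$-regular, take the local ring at $C$ of its model over $R'$. It dominates $\OO_i$ and $\OO_{i+1}$ by Remark~\ref{Rem:Horizontal}. Otherwise, consider the sequence \eqref{Eq:Blowups} for this edge. The ring $B_0$ dominates $\OO_i$ and $\OO_{i+1}$. Since $\ell=p_i^w\notin\Pen_C$, the divisor $C$ is a closed point of degree at least $2$ of the exceptional curve $\p^1_\ell$. Since $s$ is a uniformiser for $w$, it has order one in $B_m$. The strict transform of $s=0$ therefore meets $\p^1_\ell$ in a single $\ell$-rational point, which is not $C$. Hence the local ring at $C$ of the blow-up of $B_m$ is a germ over both pencils.

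By $(a)$ and $(b)$, all the $p_i$ have the same germ, and it contains the $x_i$. The local rings at $C$ of the models of $e$ and $e'$ over $R'$ are germs over $p_1$ and $p_n$, so they are equal to it. The local rings of the models over $R$ are obtained by adjoining $R$, which is integral over $R'$ and has the same residue field.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Fixed}$]
Let $w$ be the Gauss valuation of the standard chart $(x,y)$, let $[f_0:f_1:f_2]$ be a family written without common factor, and let $C\subset\p^2_\k$ be an irreducible curve. Denote by $B$ the local ring of $\p^2_R$ at $C$.

Suppose that $C$ is not contractible. Then $C$ meets the affine plane, and $\Pen_C=\emptyset$ by Lemma~\ref{Lem:Contractible}. The functions $f_0/f_2$ and $f_1/f_2$ are $w$-normalised generators of pencils. As $\Pen(F)$ is connected, they belong to $B$ by Proposition~\ref{Prop:Germ}. They therefore belong to the local ring at $C$ of $\p^2_{R'}$, for some $R'$. In this factorial ring the $f_i$ have no common factor, so $f_2$ is a unit and $C$ is not a fixed curve.

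If $C$ is contractible, choose $\psi=(P,Q)\in\Bir(\p^2)$ sending $C$ birationally onto the line $y=0$. The family $\psi^{-1}\theta_t\psi$ reduces to the identity. If $C$ were not one of its fixed curves, the pull-back by this family would send $B$ into $B$. But it sends $P\in B$ to $P+t/Q\notin B$.
\end{proof}

\section{Existence of wild families}
\subsection{Non-regular edges and triangles}
We fix a Gauss valuation $v$, and write $M_e=M_e^v$.

\begin{notation}
Let $e$ be an edge that is not $v$-regular. We denote by $w_e$ the Gauss valuation of a pair of $v$-normalised generators of its two pencils. Then $e$ is $w_e$-regular and $M_e=M_e^{w_e}$. We denote by $\Gamma_e$ the centre of $v$ on $M_e$, viewed as a divisor of $\k(w_e)$.
\end{notation}

\begin{lemma}\label{Lem:Exit}
Let $e$ be an edge that is not $v$-regular, and put $w=w_e$, $\Gamma=\Gamma_e$. If a path $p_1,\dots,p_n$ starts at a vertex of $e$ and ends with a $v$-regular edge, then some $p_i^w$ belongs to $\Pen_\Gamma$.
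\end{lemma}
\begin{proof}
Suppose not, and let $x_i$ be a $w$-normalised generator of $p_i$. By Proposition~\ref{Prop:Germ}, the $x_i$ lie in the local ring of $M_e$ at $\Gamma$. Their images in its residue field $\k(\Gamma)$ are non-constant, because $\Gamma$ has positive degree over $p_i^w$. Since $v$ dominates this ring, $\k(\Gamma)$ embeds in $\k(v)$. So the $x_i$ are $v$-normalised, and their $v$-residues lie in a field of transcendence degree one. The last edge is then not $v$-regular.
\end{proof}

\begin{lemma}\label{Lem:Triangle}
After renumbering, the vertices of a triangle have $v$-normalised generators $z_1,z_2,z_3$ such that
\[z_3=z_1+az_2(1+\rho z_1)\qquad\text{for some } a,\rho\in R\setminus\{0\}.\]
\end{lemma}
\begin{proof}
Take generators with $x_1x_2x_3=1$, and write $x_i=c_i+r_iz_i$ as in Lemma~\ref{Lem:Normalised}. Replacing $z_i$ by $z_i-1$ if necessary, we have $v(c_i)\le v(r_i)$, so that $x_i=c_i(1+\rho_iz_i)$ with $\rho_i\in R\setminus\{0\}$. Observe that
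\[v(\rho_i)=\max_{c\in K^*}v(cx_i-1)=\max_{c\in K^*}v(cx_i^{-1}-1).\]
Renumber so that $v(\rho_3)\le v(\rho_1)\le v(\rho_2)$, and put $\rho=\rho_1$, $a=\rho_2/\rho_1$. Then $x_3^{-1}=c_1c_2(1+\rho z)$, where $z=z_1+az_2(1+\rho z_1)$ and $v(1+\rho z)=0$. If the residue of $z$ were a constant $\lambda\in\k$, then $1+\rho\lambda$ would be a unit, and $c=(c_1c_2(1+\rho\lambda))^{-1}$ would satisfy $v(cx_3^{-1}-1)>v(\rho)\ge v(\rho_3)$. This is impossible. So $z$ is normalised, and we replace $z_3$ by $z$.
\end{proof}

\subsection{A cocycle on the graph of pencils}
Let $w$ be another Gauss valuation, let $\Gamma,C$ be divisors of $\k(w)$ with $\dist(\Pen_\Gamma,\Pen_C)\ge2$, and let $B$ be a subring of $F$.

\begin{definition}\label{Def:Marked}
For a vertex $p$ of $\Pen(F)$, we put $\chi(p)=1$ if $p^w$ is at distance at most $1$ from $\Pen_C$, and $\chi(p)=0$ otherwise. An edge $e$ is \emph{marked} if it is not $v$-regular, if $w_e=w$ and $\Gamma_e=\Gamma$, and if $C$ is a curve of the special fibre of $M_e$ at which the local ring of $M_e$ is $B$.
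\end{definition}

\begin{proposition}\label{Prop:Cocycle}
There is an integer-valued function $\Phi$ on the vertices of $\Pen(F)$ such that, for each edge $\{p,q\}$,
\[\Phi(q)-\Phi(p)=\begin{cases}\chi(q)-\chi(p)&\text{if the edge is marked,}\\0&\text{otherwise.}\end{cases}\]
\end{proposition}
\begin{proof}
By Proposition~\ref{Prop:Wright}, it suffices to check that the right-hand side sums to zero around each triangle $p_1,p_2,p_3$. If some $p_i^w$ is in $\Pen_C$, then $\chi=1$ on all three vertices by Lemma~\ref{Lem:Special}, and each term is zero. So we assume that no $p_i^w$ is in $\Pen_C$. On the model of a marked edge, $C$ then dominates both factors, as does $\Gamma$. Let $z_i,a,\rho$ be as in Lemma~\ref{Lem:Triangle}, so that
\[1+\rho z_3=(1+\rho z_1)(1+a\rho z_2),\quad z_1=\frac{z_3-az_2}{1+a\rho z_2},\quad z_2=\frac{z_3-z_1}{a(1+\rho z_1)}.\]

$(a)$ Suppose that $a$ is a unit. The models of the three edges share the open set $\Spec R[z_1,z_2,(1+\rho z_3)^{-1}]$. Its complement in each special fibre is a union of fibres of the two projections. So if one edge is marked, this open set contains the generic points of $\Gamma$ and $C$, and all three edges are marked. The sum then telescopes.

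$(b)$ Suppose that $a\in\m$. The $v$-residues of $z_1$ and $z_3$ are equal, so the centre of $v$ on the model of $\{p_1,p_3\}$ is the diagonal. If this edge is marked, then $p_1^w,p_3^w\in\Pen_\Gamma$ and $\chi(p_1)=\chi(p_3)=0$. This edge thus always contributes zero. The models of the other two edges share the open set $\Spec R[z_1,z_2,(1+a\rho z_2)^{-1}]$. As in $(a)$, either both are marked or neither is. If both are, then $z_1$ and $z_3$ are $w$-normalised and have the same $w$-residue. Hence $\chi(p_1)=\chi(p_3)$, and the two contributions cancel.
\end{proof}

\subsection{Two contractible curves that are far apart}
The length of the iterates of a Halphen twist grows linearly \cite{BF19}. We need a stronger estimate of this kind, in which the ends of the path are free to move in two sets $\Pen_\Gamma$ and $\Pen_C$.

\begin{lemma}\label{Lem:Far}
Let $\psi\in\Bir(\p^2)$ have degree $d$ and exactly nine base-points. Let $\Gamma$ be a line avoiding the base-points of $\psi$, and let $C$ be the preimage of a line avoiding those of $\psi^{-1}$. Then
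\[\dist(\Pen_\Gamma,\Pen_C)>\tfrac23\bigl(\sqrt{d-1}-\sqrt{10}\bigr).\]
\end{lemma}
\begin{proof}
Let $S$ be the blow-up of the nine points, on which $\Gamma$ and $C$ are smooth curves. Take a path $p_0,\dots,p_n$ from $\Pen_\Gamma$ to $\Pen_C$, and a sequence of blow-ups $S'\to S$ that makes all the $p_i$ base-point free. Let $f_i$ be the class of a fibre of $p_i$ on $S'$. Let $\kappa,\Lambda,\Lambda'$ be the pull-backs to $S'$ of $-K_S,\Gamma,C$. We have
\begin{gather*}
\kappa^2=f_i^2=0,\qquad \Lambda^2=\Lambda'^2=f_i\cdot f_{i+1}=1,\\
\Lambda\cdot\kappa=\Lambda'\cdot\kappa=3,\qquad \Lambda\cdot\Lambda'=d.
\end{gather*}
Let $E_j$ be the total transforms of the exceptional curves of $S'\to S$. Then $\kappa=-K_{S'}+\sum E_j$, so
\[f_i\cdot\kappa=2+\sum_j f_i\cdot E_j\ge2.\]
The strict transform of $\Gamma$ has class $\Lambda-\sum m_jE_j$ with $m_j\in\{0,1\}$, and its intersection with $f_0$ is at most $1$. Hence $f_0\cdot\Lambda<f_0\cdot\kappa$. In the same way, $f_n\cdot\Lambda'<f_n\cdot\kappa$.

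By the Hodge index theorem, $\|u\|=\sqrt{-u^2}$ is a seminorm on $\kappa^\perp$. The classes $u_i=f_i/(f_i\cdot\kappa)$, $u=\Lambda/3$ and $u'=\Lambda'/3$ all have intersection $1$ with $\kappa$, and the relations above give
\begin{gather*}
\|u-u'\|^2=\tfrac{2}{9}(d-1),\qquad \|u_i-u_{i+1}\|^2\le\tfrac12,\\
\|u-u_0\|^2<\tfrac59,\qquad \|u'-u_n\|^2<\tfrac59.
\end{gather*}
The triangle inequality yields $\frac13\sqrt{2(d-1)}<\frac23\sqrt5+\frac{n}{\sqrt2}$, as required.
\end{proof}

For each $a\ge1$ there are maps of degree $36a^2+1$ with exactly nine base-points \cite[Proposition~2.4 and Corollary~6.3]{BC}. They are built by composing quadratic maps based at general points, which is possible in any characteristic. For these maps the lemma gives $\dist(\Pen_\Gamma,\Pen_C)\ge4a-2$.

\subsection{The examples}
\begin{proof}[Proof of Theorem~$\ref{Thm:Wild}$]
Take such a map $\psi$ with $4a\ge N+6$. Composing with linear maps, we arrange that the line $y=0$ avoids the base-points of $\psi$ and of $\psi^{-1}$. Let $(x,y)$ be the standard chart of $F$, and put
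\[(X,Y)=(x,ty),\qquad (P,Q)=\psi(X,Y).\]
Let $v$ be the Gauss valuation of $(x,y)$, and $w$ that of $(X,Y)$. We identify $\k(w)$ with the subfield $\k(X,Y)=\k(P,Q)$ of $F$. Let $\Gamma$ be the line $Y=0$ of the $(X,Y)$-plane, and $C$ the line $Q=0$ of the $(P,Q)$-plane. By Lemma~\ref{Lem:Far},
\begin{equation}\label{Eq:Far}
\dist(\Pen_\Gamma,\Pen_C)\ge N+4.
\end{equation}
If a divisor $D$ of $\k(w)$ is a curve on a smooth surface $S$, the local ring of $S\times\Spec R$ at the curve $D$ of the special fibre does not depend on $S$. We denote it by $B_D\subset F$. The valuation $v$ dominates $B_\Gamma=R[X,Y]_{(\m,Y)}$. We apply Definition~\ref{Def:Marked} and Proposition~\ref{Prop:Cocycle} with $B=B_C$.

The pull-back by the map $\varphi$ of \eqref{Eq:Example} is the automorphism $g$ of $F$ given by
\[g(P)=P+t^2/Q,\qquad g(Q)=Q.\]
It preserves $w$ and acts trivially on $\k(w)$. Moreover $g(B_C)\ne B_C$, since $P\in B_C$ and $t^2/Q\notin B_C$.

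$(a)$ \emph{The map $\varphi$ is a morphism on $\A^1$, with $\varphi(0)=\id$.} For $t\ne0$ it is a composition of morphisms. In the $(P,Q)$-plane, $\Gamma$ is a curve of degree $\deg\psi>1$, so $B_\Gamma$ is a localisation of $R[P,Q,Q^{-1}]$. Hence $g$ preserves $B_\Gamma$ and is the identity modulo $t^2B_\Gamma$. We get $g(x)-x\in t^2B_\Gamma$ and $g(y)-y\in tB_\Gamma$. So $g$ preserves $v$ and acts trivially on $\k(v)$. The birational map of $\A^1\times\p^2$ is thus a local isomorphism at the generic point of the fibre $t=0$, and induces the identity on it.

$(b)$ \emph{If $g_1,g_2\in\G$ and $g_2$ has length at most $N$, then $\Phi(g_1g_2K(x))=\Phi(g_1K(x))$.} There is a path with at most $N+1$ edges from $g_1K(x)$ to $g_1g_2K(x)$. Suppose that $\Phi$ changes along one of its edges $e$, and let $p$ be the first vertex of $e$. Then $e$ is marked, and $\chi$ is not constant on $e$, so $\dist(p^w,\Pen_C)\le2$. Go back from $p$ to $g_1K(x)$, and continue to $g_1K(y)$. This path has at most $N+1$ edges, and the last one is $v$-regular. Lemmas~\ref{Lem:Exit} and~\ref{Lem:Special} give $\dist(p^w,\Pen_\Gamma)\le N+1$, which contradicts \eqref{Eq:Far}.

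$(c)$ \emph{We have $\Phi(gK(x))=\Phi(K(x))+1$.} Choose a path $r_0,\dots,r_n$ in $\Pen(\k(w))$ from $\k(X)\in\Pen_\Gamma$ to $\k(Q)\in\Pen_C$. Extending scalars gives a path $p_0,\dots,p_n$ in $\Pen(F)$ from $K(x)$ to $K(Q)$, with $p_i^w=r_i$. Thus $\chi(p_0)=0$ and $\chi(p_n)=1$.

Let $e=\{p_i,p_{i+1}\}$ be an edge on which $\chi$ is not constant. The distances of $r_i,r_{i+1}$ to $\Pen_C$ are $1$ and $2$ in some order, so neither belongs to $\Pen_C\cup\Pen_\Gamma$. By Remark~\ref{Rem:Horizontal}, $\Gamma$ and $C$ are curves on the corresponding surface $S=\p^1\times\p^1$, and dominate both factors. Since $v$ dominates $B_\Gamma$, the coordinates of $S$ are $v$-normalised, $M_e=S\times\Spec R$, and $e$ is marked. Summing along the path, we find
\[\Phi(K(Q))-\Phi(K(x))=\chi(p_n)-\chi(p_0)=1.\]

Now consider the path $gp_0,\dots,gp_n$ from $gK(x)$ to $gK(Q)=K(Q)$. We have $\chi(gp_i)=\chi(p_i)$, because $g$ acts trivially on $\k(w)$. If $\chi$ is not constant on an edge $ge$ of this path, then $e$ is marked. As $g$ preserves $v$, the local ring of $M_{ge}$ at $C$ is $g(B_C)\ne B_C$, so $ge$ is not marked. Hence $\Phi$ is constant along this second path, which proves $(c)$.

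By $(b)$ and $(c)$, $g$ is not a product of families of length at most $N$.
\end{proof}

With the Euclidean topology of \cite{BF13}, the group $\Bir(\p^2_{\mathbb C})$ is compactly generated, and even compactly presented \cite{Zim}. In a locally compact group, all compact generating sets give bi-Lipschitz equivalent word metrics. This fails here, whichever set one starts from.

\begin{corollary}\label{Coro:Word}
Let $\Sigma$ be a compact generating set of $\Bir(\p^2_{\mathbb C})$. There is a morphism $\varphi\colon\A^1\to\Bir(\p^2_{\mathbb C})$ with $\varphi(0)=\id$ such that the word length of $\varphi(t)$ with respect to $\Sigma$ tends to infinity as $t\ne0$ tends to $0$. In particular, the compact generating set $\Sigma\cup\varphi(\{|t|\le1\})$ is unbounded for the word metric of $\Sigma$.
\end{corollary}
\begin{proof}
Let $\Bir_d$ be the variety of triples of forms of degree $d$, up to scalars, that define birational maps. By \cite[\S5]{BF13}, a compact subset of $\Bir(\p^2_{\mathbb C})$ consists of maps of degree at most some $d$, and its preimage in $\Bir_d$ is compact. Apply this to $\Sigma\cup\Sigma^{-1}\cup\{\id\}$, and take $\varphi$ as in Theorem~\ref{Thm:Wild} with $N=d$.

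Suppose that $\varphi(t_j)$ has word length at most $m$ for a sequence of non-zero $t_j$ tending to $0$. Let $Z\subset\A^1\times(\Bir_d)^m$ be the Zariski closed set of the $(t,h_1,\dots,h_m)$ such that $\varphi(t)$ is the composition of the maps $h_i$. By compactness, some point of $Z$ with $t=0$ lies in the closure of $Z\cap\{t\ne0\}$. There is then an irreducible curve in $Z$ through this point on which $t$ is not constant. On its normalisation, $\varphi$ is a product of families of degree at most $d$, a contradiction.
\end{proof}

\section{Generation by composition and rescaling}
Let $H$ be as in Theorem~\ref{Thm:Generation}. Two charts have the same Gauss valuation if and only if the change of coordinates between them belongs to $\G$. We call them \emph{equivalent}, and write $\sim$, if it belongs to $H$.

\begin{proposition}\label{Prop:Equivalent}
Let $v$ be a Gauss valuation, and let $p_0,\dots,p_n$, with $n\ge1$, be a path whose first and last edges are $v$-regular. If $x_i$ is a $v$-normalised generator of $p_i$, then $(x_0,x_1)\sim(x_{n-1},x_n)$.
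\end{proposition}
\begin{proof}
By Lemmas~\ref{Lem:Jonq} and~\ref{Lem:Normalised}, neither the choice of the generators nor their order in a chart matters. We argue by induction on $n$, for all $v$ at once. Let $\OO_i$ be the valuation ring of $v$ in $p_i$. The case $n=1$ is trivial. If $n=2$, the residues of $x_0$ and $x_2$ are both transcendental over the residue field of $\OO_1$. As in Lemma~\ref{Lem:Normalised}, $x_0$ and $x_2$ differ by an element of $\PGL(2,\OO_1)$, and Lemma~\ref{Lem:Jonq} applies.

Let $n\ge3$. If $e=\{p_1,p_2\}$ is $v$-regular, we apply induction to $p_0,p_1,p_2$ and to $p_1,\dots,p_n$. Otherwise, put $w=w_e$ and $\Gamma=\Gamma_e$, and let $B$ be the local ring of $M_e$ at $\Gamma$. By Lemma~\ref{Lem:Exit}, there is a smallest $j\ge2$ such that $p_j^w\in\Pen_\Gamma$. Put $e'=\{p_{j-1},p_j\}$.

We claim that $e'$ is $w$-regular, that $\Gamma$ is a curve dominating both factors of the special fibre of $M^w_{e'}$, and that the local ring there is $B$. This is clear if $j=2$. If $j>2$, then $p^w_{j-1}\ne p^w_j$, so $e'$ is $w$-regular by Lemma~\ref{Lem:Special}. The rest follows from Remark~\ref{Rem:Horizontal} and from Proposition~\ref{Prop:Germ}, applied to $p_2,\dots,p_{j-1}$.

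Since $v$ dominates $B$, the coordinates of $M^w_{e'}$ are $v$-normalised. Hence $w$ is the Gauss valuation of $(x_j,x_{j-1})$, and in particular $j<n$. The induction hypothesis, applied to $w$ and to $p_1,\dots,p_j$, gives
\begin{equation}\label{Eq:Inner}
(x_1,x_2)\sim(x_j,x_{j-1}).
\end{equation}

Denote $v$-residues by a bar. The curve $\Gamma$ has degree $1$ over $p_j^w$, so the residue field of $B$ is the subfield $\k(\bar x_j)$ of $\k(v)$. It contains $\k(\bar x_1)$, which is algebraically closed in $\k(v)=\k(\bar x_0,\bar x_1)$. So these two subfields are equal, and $p_j^v=\k(\bar x_j)$. By Lemma~\ref{Lem:Special}$(2)$, $v$ is the Gauss valuation of some chart $(x_j,z)$.

The value group of $\OO_i$ is that of $K$. By the Smith normal form over a valuation ring, we can write
\[x_0=A_1\bigl(a\cdot A_2(x_2)\bigr),\qquad z=A_3\bigl(b\cdot A_4(x_{j-1})\bigr),\]
with $a,b\in K^*$, $A_1,A_2\in\PGL(2,\OO_1)$ and $A_3,A_4\in\PGL(2,\OO_j)$. By \eqref{Eq:Inner} and Lemma~\ref{Lem:Jonq}, we have $(x_1,A_2(x_2))\sim(x_j,A_4(x_{j-1}))$. The rescaled charts $(x_1,aA_2(x_2))$ and $(x_j,bA_4(x_{j-1}))$ both have Gauss valuation $v$, so they are equivalent by the hypothesis on $H$. Using Lemma~\ref{Lem:Jonq} again, we get $(x_1,x_0)\sim(x_j,z)$. Finally, the path $K(z),p_j,\dots,p_n$ has $n-j+1<n$ edges, so $(z,x_j)\sim(x_{n-1},x_n)$ by induction.
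\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Generation}$]
Since $\Pen(F)$ is connected, Proposition~\ref{Prop:Equivalent} shows that any two charts with the same Gauss valuation are equivalent. This means that $H=\G$.
\end{proof}

\section{The Lie algebra}
From now on $\k$ has characteristic $0$, so that $K$ is the field of Puiseux series. Let $\mathcal A\subset\k(x,y)$ be the ring obtained from $\k[x,y]$ by inverting the equations of all contractible curves. It is the intersection of the local rings of the non-contractible curves. Cremona transformations permute these curves, so they preserve $\mathcal A$ and the Lie algebra
\[\g=\Der_\k(\mathcal A)=\mathcal A\,\partial_x\oplus\mathcal A\,\partial_y.\]
As the line at infinity is contractible, $\g$ consists of the vector fields that satisfy condition $(3)$ of Theorem~\ref{Thm:Lie}.

\begin{lemma}\label{Lem:Generated}
The Lie algebra $\g$ is generated by the conjugates of $\partial_y$.
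\end{lemma}
\begin{proof}
Let $\h\subset\g$ be the Lie algebra that they generate. It is invariant under $\Bir(\p^2)$. For $f\in\k(x)^*$, the fields $f\partial_y$ and $fy^2\partial_y$ are conjugate to $\partial_y$, and so $fy\partial_y=\frac12[\partial_y,fy^2\partial_y]\in\h$. The same holds with $x$ and $y$ exchanged. The equalities
\[[y^j\partial_x,x\partial_y]=y^j\partial_y-jxy^{j-1}\partial_x,\qquad [x^i\partial_y,y^{j+1}\partial_y]=(j+1)x^iy^j\partial_y\]
then show that $\h$ contains all polynomial vector fields.

We now express multiplication by a function through double brackets, a standard device for Lie algebras of vector fields (compare \cite{Jor}). For $\xi=a\partial_x+b\partial_y$ and $h\in\k[x,y]$, expanding gives
\[[x^2\partial_x,[h\partial_x,\xi]]-2[x\partial_x,[xh\partial_x,\xi]]+[\partial_x,[x^2h\partial_x,\xi]]=-4ha\,\partial_x.\]
By this identity and the symmetric one, the ring $\mathcal A'=\{f\in\k(x,y)\mid f\h\subset\h\}$ contains $\k[x,y]$. It is invariant under $\Bir(\p^2)$, so it contains all the $1/(x-c)$, and hence the principal ideal domain $\k(x)[y]$.

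Let $f\in\k[x,y]\setminus\k[x]$ be the irreducible equation of a contractible curve. This curve is the line $Q=0$ for some birational coordinates $(P,Q)$, and $1/Q\in\mathcal A'$ by invariance. Write $1/Q=u/(fu')$ in lowest terms in $\k(x)[y]$. B\'ezout's identity gives $1/(fu')\in\mathcal A'$, so $1/f\in\mathcal A'$. Thus $\mathcal A\subset\mathcal A'$, and $\h=\g$.
\end{proof}

Let $\OO_v$ be the valuation ring of the standard Gauss valuation. The group $\G$ acts on $\OO_v/t^n\OO_v=\k(x,y)\otimes_\k R/t^nR$. Two families are \emph{congruent modulo $t^n$} if they induce the same automorphism of this ring.

\begin{lemma}\label{Lem:Exp}
For $\xi\in\g$, $\varepsilon\in\m$ and $n\ge1$, the automorphism $\exp(\varepsilon\xi)$ of $\OO_v/t^n\OO_v$ is induced by a tame family.
\end{lemma}
\begin{proof}
By Lemma~\ref{Lem:Generated}, $\xi$ is a linear combination of iterated brackets of conjugates $\xi_1,\dots,\xi_r$ of $\partial_y$, each bracket having at most $l$ entries, for some $l$. For $1\le i\le l$, choose $\varepsilon_i\in\m$ with $\varepsilon_i^i=\varepsilon$. The derivations $\varepsilon_i\xi_j$ of $\OO_v/t^n\OO_v$ generate a Lie algebra $\mathfrak n$ over $\k$ that contains $\varepsilon\xi$. It is nilpotent and finitely generated, hence of finite dimension, and $\exp(\mathfrak n)$ is a unipotent algebraic group. The one-parameter groups $\exp(\k\varepsilon_i\xi_j)$ generate a closed connected subgroup whose Lie algebra contains the $\varepsilon_i\xi_j$. This subgroup is therefore the whole of $\exp(\mathfrak n)$. Finally, for $\lambda\in\k$, the automorphism $\exp(\lambda\varepsilon_i\xi_j)$ is induced by the conjugate of the translation $(x,y+\lambda\varepsilon_i)$ by a constant map, which is tame.
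\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Lie}$]
The equivalence of $(2)$ and $(3)$ is Lemma~\ref{Lem:Generated}.

Let $\varphi$ be a family that reduces to the identity. It is defined over $\k[[s]]$, where $s=t^{1/m}$ for some $m$. By Theorem~\ref{Thm:Fixed}, $\varphi^*x$ and $\varphi^*y$ lie in the local ring of $\p^2_{\k[[s]]}$ at each non-contractible curve of the special fibre. Their expansions in powers of $s$ thus have coefficients in $\mathcal A$. This proves $(1)\Rightarrow(3)$, for formal families as well.

As $\mathcal A$ is a localisation of $\k[x,y]$, it also follows that $\varphi$ induces an automorphism of $\mathcal A[s]/(s^{mn})$ that is trivial modulo $s$. If such an automorphism is trivial modulo $s^i$, then it agrees modulo $s^{i+1}$ with $\exp(s^i\xi_i)$ for some $\xi_i\in\g$. By induction, $\varphi$ acts modulo $t^n$ as a product of these exponentials. By Lemma~\ref{Lem:Exp}, it is congruent to a tame family. Every family is the product of a constant family and one that reduces to the identity, so the last assertion of the theorem holds.

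It remains to prove $(3)\Rightarrow(1)$. For $\xi\in\g$, Lemma~\ref{Lem:Exp} gives a tame family that acts as $\id+t\xi$ modulo $t^2$. Write it as a word in $\sigma$ and elements of $\PGL(3,R)$, and truncate the entries of the matrices modulo $t^2$. They become polynomials in some $s=t^{1/m}$, and the action modulo $t^2$ is unchanged. The resulting word is a morphism from a neighbourhood of $s=0$ in $\A^1$ to $\Bir(\p^2)$, equal to $\id+s^m\xi+O(s^{2m})$.
\end{proof}

\end{document}
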